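\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\M{\overline{\mathcal{M}}}
\def\Mo{\mathcal{M}}
\def\C{\mathbb{C}}
\def\V{\mathbb{V}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\begin{document}

\title[The first log canonical map]{The first log canonical map of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all large $g$ the linear system $|K+\delta_0|$ on $\M_g$ defines a generically finite map.
In particular, there are $3g-2$ algebraically independent Teichm\"uller cusp forms of weight $13$.
The sections are attached to graphs with an elliptic cusp form at every vertex, and we compute their expansions to second order along a boundary stratum.
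The same construction shows that the logarithmic geometric genus of $\Mo_g$ is at least $g^{(1-o(1))g}$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The purpose of this paper is to find, for large $g$, the least $m$ such that the log pluricanonical system $|m(K+\delta)|$ on $\M_g$ defines a generically finite map.
We show that $m=1$.

The class $K+\delta=13\lambda-\delta$ is ample \cite{HM,CH}, so its high multiples embed the coarse moduli space.
High multiples of the classes $s\lambda-\delta$ have been studied extensively, and Bakker and Grushevsky \cite{BG} recently found the order of magnitude of the least $s$ for which they have sections.
Such asymptotic results give no sections of $K+\delta$ itself, and the Kawamata--Viehweg theorem does not apply, because $\delta$ is not big.
In genus $0$, the class $K+\delta$ is very ample on $\M_{0,n}$ \cite{KT}.

On $\M_g$, the sections of $K+\delta$ are the Teichm\"uller cusp forms of weight $13$.
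They are also the classes in the last step of the Hodge filtration of $H^{3g-3}(\Mo_g)$.
Holomorphic vertex operator algebras give Teichm\"uller modular forms in every genus \cite{CC}, but only in weights divisible by $4$.
The top weight classes in $H^6(\Mo_3)$, $H^{15}(\Mo_6)$ and $H^{27}(\Mo_{10})$ found in \cite{Looijenga,CGP} give sections of $K+\delta$ for $g=3,6,10$.
As far as we know, even the existence of one nonzero section was known only for finitely many $g$.

\subsection{Definitions}

We work over $\C$, and all moduli spaces are stacks.
We write $K$ for the canonical class and $\delta$ for the total boundary of any product of spaces $\M_{h,m}$.
A section of $K$ is a \emph{canonical form}, and a section of $K+\delta$ is a \emph{log canonical form}.
The divisor of irreducible nodal curves in $\M_g$ is $\delta_0$.

For a stable graph $G$, let $\M_G$ be the product of the moduli spaces of its vertices.
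For a set $S$ of edges, $G/S$ is the graph obtained by contracting them.
We fix an order on the edges of each graph.
The iterated residue of a log canonical form $\omega$ along the stratum of $G$ is then a log canonical form $\Res_G\omega$ on $\M_G$.
For an isomorphism $\sigma$ of graphs, $\sgn(\sigma)$ is the sign of the induced bijection of ordered edge sets.

Let $S_k$ be the space of cusp forms of weight $k$ for $SL_2(\mathbb{Z})$.
A point of $\Mo_{1,d}$ is given by a modulus $\tau$ and points $z_1,\dots,z_d\in\C/(\mathbb{Z}+\tau\mathbb{Z})$, taken up to translation.
For odd $d$ and $f\in S_{d+1}$, the form
\[
\alpha_f=f(\tau)\,d\tau\wedge d(z_2-z_1)\wedge\dots\wedge d(z_d-z_1)
\]
extends to a canonical form on $\M_{1,d}$; see \cite{FP}.

We call a graph \emph{admissible} if it is connected, has $g-1$ edges, has no loops, multiple edges or bridges, and all its degrees $d_v$ are odd.
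We give every vertex genus $1$, which makes it a stable graph of genus $g$.
A \emph{decoration} of an admissible graph $\Gamma$ is a tuple $f=(f_v)$ with $f_v\in S_{d_v+1}$.
It defines a canonical form
\[
\alpha(\Gamma,f)=\boxtimes_v\,\alpha_{f_v}
\]
on $\M_\Gamma$.
Its sign depends on orders of the vertices and half-edges, which we fix.

\subsection{Forms attached to graphs}

Our main tool extends these forms from the boundary to $\M_g$.

\begin{thm}
For every decorated admissible graph $(\Gamma,f)$ there is a form $\omega(\Gamma,f)\in H^0(\M_g,K+\delta_0)$ such that
\[
\Res_G\omega(\Gamma,f)=\sum_{\sigma:G\xrightarrow{\sim}\Gamma}\sgn(\sigma)\,\sigma^*\alpha(\Gamma,f)
\]
for every stable graph $G$ with $g-1$ edges.
\end{thm}

The proof uses Deligne's weight spectral sequence, written in terms of graphs as in \cite{GK}.
The use of elliptic cusp forms in this spectral sequence comes from \cite{CLP,PW,CLPW}.
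In the weight $11$ complexes of \cite{PW,CLPW}, a single vertex carries a class coming from the cusp form of weight $12$.
Here every vertex carries a cusp form, and a theorem of Petersen \cite{Petersen} shows that the obstruction vanishes.

\subsection{The logarithmic geometric genus}

Counting graphs gives the following bound.

\begin{thm}
For every $\epsilon>0$ and all large $g$,
\[
\dim H^0(\M_g,K+\delta_0)\geq g^{(1-\epsilon)g}.
\]
\end{thm}

\subsection{The log canonical map}

A large linear system can still have a small image.
In fact the residues in Theorem 1 detect only the moduli $\tau_v$ of the elliptic components.
They see neither the positions of the nodes nor the smoothing parameters.
We recover these from the second order terms of the forms attached to nearby graphs, and obtain our main result.

\begin{thm}
For all large $g$, the rational map defined by $|K+\delta_0|$ on $\M_g$ is generically finite onto its image.
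Hence so is the map defined by $|K+\delta|$.
\end{thm}

Thus the function field of $\Mo_g$ is a finite extension of the field generated by ratios of cusp forms of weight $13$.

Our results stop short of two natural statements.
We do not prove that the map in Theorem 3 is birational.
We also cannot remove the pole along $\delta_0$, so we do not decide whether $\M_g$ has a nonzero canonical form.

\section{Basic facts}

\subsection{Pure forms}

Let $X$ be a product of spaces $\M_{h,m}$, with dimension $N$ and interior $U$.
By \cite[Section 3.2]{Deligne}, the log canonical forms on $X$ are identified with $F^NH^N(U,\C)$.
Every mixed Hodge structure has a Deligne splitting $\bigoplus I^{p,q}$, which is functorial and compatible with tensor products; see \cite[Theorem 2.13]{CKS} and \cite[Chapter 3]{PS}.
Since $F^{N+1}H^N(U,\C)=0$, we get
\[
H^0(X,K+\delta)=\bigoplus_{k\geq0}I^{N,k}.
\]
We say that the forms in $I^{N,k}$ are \emph{pure of depth $k$}.
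The pure forms of depth $0$ are the canonical forms.

The following proposition restates standard results.
For the weight spectral sequence of the stacks $\M_{h,m}$, see \cite{GK,PW}.

\begin{prop}\label{hodge}
\
\begin{enumerate}
\item
A pure form of depth $k$ is determined by its residues along the strata of codimension $k$.
\item
Its residue along a stratum of codimension $j$ is pure of depth $k-j$, and is zero if $j>k$.
Exterior products of pure forms on different factors are pure, and the depths add.
Renumbering marked points or factors preserves purity and depth.
\item
Let $X=\M_{h,m}$.
Suppose that a canonical form $\beta_G$ on $\M_G$ is given for each stable graph $G$ with $k$ edges, and that $\sigma^*\beta_{G'}=\sgn(\sigma)\beta_G$ for all isomorphisms $\sigma:G\to G'$.
If the Gysin image of $\beta_G$ in $H^1(\M_{G/e},K)$ is zero for all $G$ and all edges $e$, then the $\beta_G$ are the residues of a pure form of depth $k$.
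\end{enumerate}
\end{prop}

\begin{proof}
The space $I^{N,k}$ maps isomorphically to $F^N\mathrm{Gr}^W_{N+k}H^N(U,\C)$.
The weight spectral sequence degenerates at $E_2$, and its first differential is a signed sum of Gysin maps.
The image of a Gysin map contains no nonzero class of type $(p,0)$.
So the $k$-fold residue identifies $I^{N,k}$ with the kernel of the first differential on collections $(\beta_G)$ of canonical forms.
This gives (1) and (3).
Residues are morphisms of mixed Hodge structures up to Tate twist, and so are the K\"unneth maps and the renumberings.
This gives (2).
\end{proof}

\subsection{A vanishing result in $g=2$}

Let $\V_{r,s}$, for $r\geq s\geq0$, be the irreducible symplectic local systems on the moduli space $\mathcal{A}_2$ of principally polarized abelian surfaces.
We give $\V_{r,s}$ weight $r+s$.
We use the following part of \cite[Theorem 2.1]{Petersen}:
\emph{if $r+s>0$ is even, then $H^4_c(\mathcal{A}_2,\V_{r,s})$ has only Hodge types $(p,p)$.}

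\begin{lemma}\label{genustwo}
If $m>0$ is even, then $H^1(\M_{2,m},K)=0$.
\end{lemma}

\begin{proof}
The dimension of $\M_{2,m}$ is $m+3$.
By Serre duality and Hodge symmetry, we must show that it has no holomorphic $(m+2)$-forms.
Let $\pi:\mathcal{C}^m\to\Mo_2$ be the $m$-th fiber power of the universal curve.
It is smooth and birational to $\M_{2,m}$.
So it is enough to show that the Hodge type $(m+2,0)$ does not occur in $H^{m+2}(\mathcal{C}^m)$.

The local system $R^j\pi_*\mathbb{Q}$ is a sum of Tate twists $\V_{r,s}(-t)$ with $r+s+2t=j$, $r+s\leq m$ and $t\geq0$.
By the Leray spectral sequence, the type $(m+2,0)$ would occur in some $H^i(\Mo_2,\V_{r,s})(-t)$ with $i+r+s+2t=m+2$.
The Hodge types $(p,q)$ of $H^i(\Mo_2,\V_{r,s})$ have $p,q\geq0$, so $t=0$.
Hence $i\geq2$.
The hyperelliptic involution acts on $\V_{r,s}$ by $(-1)^{r+s}$, so $r+s$ and $i$ are even.
The coarse space of $\Mo_2$ is affine of dimension $3$, so $i\leq3$.
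Thus $i=2$ and $r+s=m$.

Now $\Mo_2$ is open in $\mathcal{A}_2$, so the lowest weight part $W_{m+2}H^2(\Mo_2,\V_{r,s})$ lies in the image of $H^2(\mathcal{A}_2,\V_{r,s})$.
This group is dual to $H^4_c(\mathcal{A}_2,\V_{r,s})$ up to Tate twist.
By Petersen's theorem it does not contain the type $(m+2,0)$.
\end{proof}

Let $A\sqcup B$ be a partition of the marked points of $\M_{2,m}$ into two nonempty sets of even size.
Let $D_{A|B}$ be the divisor of curves with two components of genus $1$, carrying $A$ and $B$.
Lemma \ref{genustwo} and Proposition \ref{hodge} give the following corollary.

\begin{cor}\label{phi}
Let $f\in S_{|A|+2}$ and $f'\in S_{|B|+2}$.
There is a unique pure form $\varphi_{A|B}(f,f')$ of depth $1$ on $\M_{2,m}$ that has residue $\alpha_f\boxtimes\alpha_{f'}$ along $D_{A|B}$ and no other poles.
\end{cor}

\section{Forms attached to graphs}

\subsection{Proof of Theorem 1}

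We prove the theorem in the following more precise form.

\begin{customthm}{1}
For every decorated admissible graph $(\Gamma,f)$ there is a unique pure form $\omega(\Gamma,f)$ of depth $g-1$ on $\M_g$ such that
\begin{equation}\label{topres}
\Res_G\omega(\Gamma,f)=\sum_{\sigma:G\xrightarrow{\sim}\Gamma}\sgn(\sigma)\,\sigma^*\alpha(\Gamma,f)
\end{equation}
for every stable graph $G$ with $g-1$ edges.
For an arbitrary stable graph $G$, the residue $\Res_G\omega(\Gamma,f)$ is zero unless $G$ is isomorphic to a contraction of $\Gamma$.
In particular, $\omega(\Gamma,f)$ is a section of $K+\delta_0$.
\end{customthm}

\begin{proof}
The right-hand sides of \eqref{topres} are compatible with isomorphisms.
An edge $e$ of $\Gamma$ joins two distinct vertices $v,w$.
Contracting it produces a vertex of genus $2$ whose valence $m=d_v+d_w-2$ is even.
The Gysin map for $e$ is the identity on the other vertices, tensored with a map to $H^1(\M_{2,m},K)$.
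It vanishes by Lemma \ref{genustwo}.
So Proposition \ref{hodge} gives existence and uniqueness.

For any $G$, the form $\Res_G\omega(\Gamma,f)$ is pure.
It is determined by the residues $\Res_{G'}\omega(\Gamma,f)$, where $G'$ has $g-1$ edges and contracts to $G$.
These are all zero unless $G$ is isomorphic to a contraction of $\Gamma$.
Finally, $\Gamma$ has no bridges, so it does not contract to a graph with a separating edge.
\end{proof}

We also need the residues one step below \eqref{topres}.
An edge $\varepsilon=vw$ of $\Gamma$ determines a partition $A\sqcup B$ of the half-edges at the genus $2$ vertex of $\Gamma/\varepsilon$.
Define a form on $\M_{\Gamma/\varepsilon}$ by
\[
\varphi(\Gamma,f,\varepsilon)=\varphi_{A|B}(f_v,f_w)\boxtimes\big(\boxtimes_{u\neq v,w}\,\alpha_{f_u}\big).
\]

\begin{lemma}\label{axis}
If $G$ has $g-2$ edges, then
\[
\Res_G\omega(\Gamma,f)=\sum_{\varepsilon}\ \sum_{\sigma:G\xrightarrow{\sim}\Gamma/\varepsilon}\pm\,\sigma^*\varphi(\Gamma,f,\varepsilon),
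\]
where $\varepsilon$ runs over the edges of $\Gamma$, and the signs come from the chosen orders.
\end{lemma}

\begin{proof}
Both sides are pure of depth $1$, so we compare their residues.
A boundary divisor of $\M_G$ is given by a graph $G'$ with an edge $e$ and an identification $G'/e=G$.
Isomorphisms $G'\to\Gamma$ correspond bijectively to the pairs $(\varepsilon,\sigma)$ for which $\sigma$ carries this divisor to $D_{A|B}$.
So the residues agree term by term with \eqref{topres}.
\end{proof}

\subsection{Proof of Theorem 2}

We use three results on labelled simple graphs with a given degree sequence $(d_v)$ and $E$ edges.
Assume that $3\leq d_v\leq D$, where $D$ is fixed and $E\to\infty$.
The number of these graphs is at least $c_D\,(2E-1)!!/\prod_v d_v!$, with $c_D>0$ \cite{BC}.
The proportion of them with no nontrivial automorphism tends to $1$ \cite{MW}.
The proportion of them that are $3$-connected also tends to $1$ \cite{Wormald}.

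Put $E=g-1$, and fix an odd integer $d\geq15$ with $2/d<\epsilon$.
Let $V$ be the largest even integer with $dV\leq 2E$, and put $r=E-dV/2$.
Then $0\leq r<d$.
Take the degree sequence with $r$ entries $d+2$ and $V-r$ entries $d$.
Each isomorphism class contains at most $V!$ labelled graphs.
So the number of isomorphism classes of admissible graphs with these degrees and without nontrivial automorphisms is at least
\[
\exp\big((1-2/d)\,g\log g-O_d(g)\big).
\]
The spaces $S_{d+1}$ and $S_{d+3}$ are nonzero, so each such graph $\Gamma$ has a decoration $f$ with $\alpha(\Gamma,f)\neq0$.
By \eqref{topres}, the form $\omega(\Gamma,f)$ has nonzero residue along $\Gamma$ and zero residue along the other graphs.
Hence these forms are linearly independent, and Theorem 2 follows. \qed

\section{Expansions along a stratum}

Let $\Gamma$ be an admissible graph.
On the interior of $\M_\Gamma$ we have local coordinates $x=(\tau_v,z_h)$, where $h$ runs over the half-edges, and the $z_h$ at each vertex are taken up to translation.
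For each edge $e=\{h,h'\}$, we glue the two tori by $(z-z_h)(z'-z_{h'})=q_e$, where $z,z'$ are their flat coordinates.
Then $(x,q)$ are local coordinates on the stack $\M_g$ near $q=0$.
We write a log canonical form as
\[
\omega=F_\omega(x,q)\;dx\wedge\bigwedge_e\frac{dq_e}{q_e},
\]
where $dx$ is the product over the vertices of the forms $d\tau\wedge d(z_2-z_1)\wedge\cdots$.
The function $F_\omega$ is holomorphic.
Setting $q_e=0$ for all $e\notin S$ gives the local expression of $\Res_{\Gamma/S}\omega$, up to sign.

\subsection{A vanishing result for Taylor coefficients}

\begin{prop}\label{diagonal}
Let $\eta$ be a linear combination of forms $\omega(\Delta,f)$ with $\Delta$ admissible, and assume that $\Res_\Gamma\eta=0$.
Then
\[
F_\eta(x,q)=\sum_e c_e(x)\,q_e^2+O(|q|^3).
\]
\end{prop}

\begin{proof}
We show first for $k=1$, and then for $k=2$, that the coefficient $c$ of $\prod_{e\in S}q_e$ is zero for every set $S$ of $k$ edges.
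In each case all terms of degree less than $k$ are already known to vanish.
The conormal bundle of the gluing map $\M_\Gamma\to\M_g$ is $\bigoplus_{e=\{h,h'\}}L_h\otimes L_{h'}$, where $L_h$ is the cotangent line at $h$.
So $c$ is a global section of
\[
(K+\delta)\otimes\bigotimes_{\{h,h'\}\in S}(L_h\otimes L_{h'})
\]
on $\M_\Gamma$.
Since $\Gamma$ has no loops or multiple edges, some vertex $v$ carries exactly one half-edge $h$ of $S$.

Let $i,j$ be two half-edges at $v$, and let $D\subset\M_\Gamma$ be the divisor where they lie alone on a rational bubble.
We claim that $c$ vanishes on $D$.
If $\Gamma^+$ is the graph of $D$, then $c|_D$ is a Taylor coefficient of $\Res_{\Gamma^+/S}\eta$.
There are two cases.
\begin{itemize}
\item
If $h\notin\{i,j\}$, the bubble meets no edge of $S$.
So $\Gamma^+/S$ has a vertex of genus $0$.
\item
If $h\in\{i,j\}$, the vertex $v$ of $\Gamma^+$ meets no edge of $S$.
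So $\Gamma^+/S$ has a vertex of genus $1$ and even valence $d_v-1$.
\end{itemize}
A contraction of an admissible graph has no vertex of genus $0$.
Its vertices of genus $1$ are vertices of the original graph, so they have odd valence.
By Theorem 1, $\Res_{\Gamma^+/S}\eta=0$ in both cases, which proves the claim.

Now fix the moduli at all other vertices.
On $\Mo_{1,d_v}$, write
\[
c=u(\tau,z)\;d\tau\wedge\bigwedge_{i\neq h}d(z_i-z_h)\otimes dz,
\]
where the last factor trivializes $L_h$.
At a general point of $D$, a generator of $K+\delta$ has a simple pole along $z_i=z_j$.
A generator of $L_h$ is $dz$ if $h\notin\{i,j\}$, and is $dz/(z_i-z_j)$ if $h\in\{i,j\}$.
By the claim, $u$ is regular along $z_i=z_j$ in the first case, and has at most a simple pole in the second.

Thus, as a function of one variable $z_i$ with $i\neq h$, the function $u$ is elliptic with at most one simple pole.
So it is constant, and $u$ depends only on $\tau$.
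The points $(\tau,z)$ and $(\tau,-z)$ define the same pointed curve, while $z\mapsto-z$ multiplies the expression above by $(-1)^{d_v}=-1$.
Hence $c=0$.
\end{proof}

\subsection{Exchanging two marked points}

Each $c_e$ can be read off from $\Res_{\Gamma/e}\eta$, so it is computed in genus $2$.
Let $A,B,f,f'$ be as in Corollary \ref{phi}, with $|A|,|B|\geq4$.
We let a permutation $\sigma$ of the marked points act on log canonical forms by $\sgn(\sigma)\sigma_*$.
For distinct $i,i'\in A$ and distinct $j,j'\in B$, put
\begin{equation}\label{theta}
\theta=\big(1-(i\,i')\big)\big(1-(j\,j')\big)(i\,j)\cdot\varphi_{A|B}(f,f').
\end{equation}
By the uniqueness in Corollary \ref{phi}, this is a signed sum of four forms $\varphi_{A'|B'}(f,f')$.
Here $A'|B'$ is obtained from $A|B$ by exchanging one of $i,i'$ with one of $j,j'$.

Near $D_{A|B}$ we use two tori $E_1,E_2$ with moduli $\tau_1,\tau_2$, flat coordinates $z,w$ and Weierstrass functions $\wp_1,\wp_2$.
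They are glued by $zw=q$.
The points of $A$ lie on $E_1$, and those of $B$ lie on $E_2$.

\begin{prop}\label{exchange}
In these coordinates, the coefficient of $\theta$ with respect to $dx\wedge dq/q$ is
\[
\pm f(\tau_1)f'(\tau_2)\big(\wp_1(z_i)-\wp_1(z_{i'})\big)\big(\wp_2(w_j)-\wp_2(w_{j'})\big)\,q^2+O(q^3).
\]
\end{prop}

\begin{proof}
Let $C_q$ be the glued curve.
Choose a holomorphic frame $\omega_1,\omega_2$ of the Hodge bundle that equals $dz,dw$ at $q=0$.
We recall the classical first order expansion \cite{Fay,Yamada}.
On the neck, $\omega_2=H(z,w)\,dz/z$ with $H$ holomorphic, $H(z,0)=0$ and $H(0,w)=-w$.
So $H=-w+zwH_1$ with $H_1$ holomorphic.
Substituting $w=q/z$, we see that the coefficient of $q$ in $\omega_2$ is a differential on $E_1$ whose only pole is at $0$, with leading term $-dz/z^2$.
Hence
\[
\omega_2=q\,(-\wp_1(z)+\mathrm{const})\,dz+O(q^2)\quad\text{on }E_1\setminus\{0\},
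\]
and similarly for $\omega_1$ on $E_2\setminus\{0\}$.
Put $W(p,p')=\omega_1(p)\omega_2(p')-\omega_2(p)\omega_1(p')$.
For two points on $E_1$ we get
\begin{equation}\label{wronskian}
W(z,z')=q\,\big(\wp_1(z)-\wp_1(z')\big)\,dz\,dz'+O(q^2).
\end{equation}
The same formula holds up to sign on $E_2$.

The form $\theta$ has no poles where marked points collide.
So for $q\neq0$,
\[
\theta=\Theta\wedge d\tau_1\wedge d\tau_2\wedge\frac{dq}q,\qquad\Theta\in H^0(C_q,\Omega^1)^{\otimes m}.
\]
Our action of permutations becomes the usual action on tensor factors.
Write $\Theta=\sum_T\Theta_T\,\omega_T$, where $\omega_T$ has the factor $\omega_1$ at the points of $T$ and $\omega_2$ at the others.

For each subset $T'$, place the points of $T'$ at fixed general positions on $E_1$, and the others on $E_2$.
The value of $\Theta$ at this configuration is holomorphic at $q=0$, because $\theta$ is logarithmic.
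The matrix of values of the $\omega_T$ at these configurations is the identity at $q=0$.
Hence each $\Theta_T$ is holomorphic at $q=0$.
Its value there is, up to sign, the coefficient of the residue of $\theta$ along the divisor where $T$ lies on $E_1$ and its complement on $E_2$.

By \eqref{theta}, $\Theta$ is antisymmetric in $i,i'$ and in $j,j'$.
Since $H^0(C_q,\Omega^1)$ has dimension $2$, we have
\[
\Theta=W(p_i,p_{i'})\,W(p_j,p_{j'})\,\Theta',
\]
where $\Theta'$ is a tensor in the remaining points.
Its coefficients are among the $\pm\Theta_T$, so they are holomorphic at $q=0$.

Now put $A$ on $E_1$ and $B$ on $E_2$.
At $q=0$ only one term of $\Theta'$ survives.
Its coefficient is $\pm\Theta_T$ with $T=(A\setminus\{i\})\cup\{j\}$.
Exactly one of the four summands of $\theta$ has a pole along the corresponding divisor, so this coefficient equals $\pm f(\tau_1)f'(\tau_2)$ at $q=0$.
The proposition follows from \eqref{wronskian}.
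\end{proof}

\section{The log canonical map}

In this section we prove the main theorem.

\begin{customthm}{3}
For all large $g$, the rational map defined by $|K+\delta_0|$ on $\M_g$ is generically finite onto its image.
\end{customthm}

\subsection{A graph and its switches}

The following lemma is proved in the appendix.

\begin{lemma}\label{graph}
For all large $g$ there is a simple bipartite graph $\Gamma$ with $g-1$ edges and minimum degree $d\geq48$ such that:
\begin{enumerate}
\item
all degrees are odd;
\item
any two vertices on the same side have at least $10$ and at most $(d-3)/3$ common neighbors;
\item
each integer is the degree of at most $d/24-1$ vertices.
\end{enumerate}
\end{lemma}

Fix such a graph.
By (2), it remains connected after any three edges are removed.
In particular it is admissible.

Let $e=vw$ be an edge, $a\neq w$ a neighbor of $v$, and $b\neq v$ a neighbor of $w$.
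The \emph{switch} $\Gamma^e_{ab}$ is obtained by replacing the edges $va,wb$ by $wa,vb$.
It has the same vertices and degrees as $\Gamma$, and $\Gamma^e_{ab}/e=\Gamma/e$.
Each new edge joins two vertices on the same side, so there are no multiple edges.
Thus $\Gamma^e_{ab}$ is admissible.
By (2), the edge $wa$ lies in a triangle, so $\Gamma^e_{ab}$ is not isomorphic to $\Gamma$.

\subsection{A base point and a decoration}

We define a point $x^0$ in the interior of $\M_\Gamma$.
Choose moduli $\tau_v^0$ whose $j$-invariants are distinct and different from $0$ and $1728$.
Number the half-edges at $v$ by $l\in\mathbb{Z}/d_v$, and put $z_l^0=l/d_v$.

The space $S_k$ consists of the products $f_0\,P(j)$, where $P$ is a polynomial of degree less than $\dim S_k$, and $f_0$ is a fixed form that vanishes in the upper half plane only where $j=0$ or $1728$.
Also $\dim S_k\geq k/12-2$ for even $k$.
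By Lemma \ref{graph}(3), we can therefore prescribe the $1$-jets of a form in $S_{d_v+1}$ at all the points $\tau_u^0$ with $d_u=d_v$.
Choose $f_v,f_v^+\in S_{d_v+1}$ such that:
\begin{itemize}
\item
both vanish to order at least $2$ at $\tau_u^0$ whenever $u\neq v$ and $d_u=d_v$;
\item
$f_v(\tau_v^0)\neq0$, and $f_v^+$ has a simple zero at $\tau_v^0$.
\end{itemize}

We write $\equiv$ for equality of $1$-jets at $x^0$, and put $U(x)=\prod_vf_v(\tau_v)$.
Then $U(x^0)\neq0$.
Let $\omega_0=\omega(\Gamma,f)$, and let $\omega_v$ be the form obtained by replacing $f_v$ with $f_v^+$.
A nontrivial automorphism of $\Gamma$ moves some vertex, so its term in \eqref{topres} has zero $1$-jet at $x^0$.
Hence
\begin{equation}\label{orderzero}
F_{\omega_0}(x,0)\equiv\pm U(x),\qquad
F_{\omega_v}(x,0)\equiv\pm U(x)\frac{f_v^+(\tau_v)}{f_v(\tau_v)}.
\end{equation}

For a neighbor $a$ of $v$, write $z_{va}$ for the position of the half-edge at $v$ that leads to $a$.
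Let $\wp_v$ be the Weierstrass function with modulus $\tau_v$.

\begin{prop}\label{eta}
Let $e=vw$ be an edge.
Let $a,a'$ be distinct neighbors of $v$ other than $w$.
Let $b,b'$ be distinct neighbors of $w$, each adjacent to neither $a$ nor $a'$.
Then there is $\eta\in H^0(\M_g,K+\delta_0)$ with $F_\eta=\sum_{e'}c_{e'}(x)q_{e'}^2+O(|q|^3)$, where $c_{e'}\equiv0$ for $e'\neq e$, and
\begin{align*}
c_e\equiv\pm U(x)&\big(\wp_v(z_{va}-z_{vw})-\wp_v(z_{va'}-z_{vw})\big)\\
\cdot&\big(\wp_w(z_{wb}-z_{wv})-\wp_w(z_{wb'}-z_{wv})\big).
\end{align*}
\end{prop}

\begin{proof}
Note that $b,b'\neq v$, since $v$ is adjacent to $a$.
We take
\[
\eta=\pm\omega(\Gamma^e_{ab},f)\pm\omega(\Gamma^e_{a'b},f)\pm\omega(\Gamma^e_{ab'},f)\pm\omega(\Gamma^e_{a'b'},f),
\]
with signs chosen below.
None of the four graphs is isomorphic to $\Gamma$, so $\Res_\Gamma\eta=0$.
Proposition \ref{diagonal} gives the shape of the expansion.

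We compute $c_{e'}$ by applying Lemma \ref{axis} with $G=\Gamma/e'$ to each of the four graphs, say to $\Delta=\Gamma^e_{ab}$.
Consider the term of an isomorphism $\sigma:\Gamma/e'\to\Delta/\varepsilon$.
If $\sigma(u)\neq u$ for some vertex $u$ that is not an end of $e'$, then this term contains the factor $f_{\sigma(u)}(\tau_u)$.
So it does not affect the $1$-jet of $c_{e'}$.

Otherwise $\varepsilon$ and $e'$ have the same ends, and $\Delta$ and $\Gamma$ have the same edges once these two ends are identified.
Then the pair of edges $\{va,wb\}$ becomes equal to $\{wa,vb\}$.
This requires identifying either $v$ with $w$, or $a$ with $b$.
Since $ab$ is not an edge of $\Gamma$, we get $e'=e$.
The graph $\Gamma/e$ has no multiple edges, because $\Gamma$ has no triangles.
So $\sigma$ is the identity.

It follows that $c_{e'}\equiv0$ for $e'\neq e$, and that each of the four graphs contributes one term to the $1$-jet of $c_e$.
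We choose the signs so that these four terms add up to $\theta\boxtimes(\boxtimes_{u\neq v,w}\,\alpha_{f_u})$, with $\theta$ as in \eqref{theta}.
The formula for $c_e$ now follows from Proposition \ref{exchange}.
\end{proof}

\subsection{Proof of Theorem 3}

Let $h$ be the half-edge numbered $l$ at a vertex $v$, and let $e=vw$ be its edge.
Let $a_{-1},a_1,a_2$ be the neighbors of $v$ along the half-edges numbered $l-1,l+1,l+2$.
They lie on the same side as $w$.
By Lemma \ref{graph}(2), at least three neighbors of $w$ are adjacent to none of them.
Since $\wp_w$ has degree $2$, we can choose two of these, $b$ and $b'$, so that the last factor in Proposition \ref{eta} is nonzero at $x^0$.
Let $\eta_h$ and $\eta_h'$ be the forms given by that proposition for $(a,a')=(a_1,a_2)$ and $(a,a')=(a_1,a_{-1})$, respectively.

Since $d_v>3$, we have $\wp_v(1/d_v)\neq\wp_v(2/d_v)$ and $\wp_v'(1/d_v)\neq0$.
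So the coefficient $c_e$ of $\eta_h$ is nonzero at $x^0$.
Since $\wp_v$ is even, the coefficient $c_e$ of $\eta_h'$ vanishes at $x^0$, and its differential there is a nonzero multiple of
\begin{equation}\label{laplace}
dz_{l+1}-2\,dz_l+dz_{l-1}.
\end{equation}

For small $t\neq0$, define a map near the point $P=(x^0,(1,\dots,1))$ by
\[
\Phi_t(x,q)=\left(\frac{F_{\omega_v}(x,tq)}{F_{\omega_0}(x,tq)},\
\frac{F_{\eta_h'}(x,tq)}{t^2F_{\omega_0}(x,tq)},\
\frac{F_{\eta_h}(x,tq)}{t^2F_{\omega_0}(x,tq)}\right)_{v,h}.
\]
By \eqref{orderzero} and Proposition \ref{eta}, this family extends holomorphically to $t=0$.
We claim that $\Phi_0$ is an immersion at $P$.
Let $\xi$ be a tangent vector in the kernel of its differential.
\begin{enumerate}
\item
By \eqref{orderzero}, the first components give $d\tau_v(\xi)=0$ for all $v$.
\item
The second components show that the forms \eqref{laplace} vanish on $\xi$ for all $v$ and $l$.
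A function on $\mathbb{Z}/d_v$ with zero second differences is constant.
The $z_l$ are taken up to translation, so the $x$-component of $\xi$ is zero.
\item
The third components now give $c_e(x^0)\,dq_e(\xi)=0$, with $c_e(x^0)\neq0$, for every edge $e$.
\end{enumerate}
Thus $\xi=0$, which proves the claim.

Therefore $\Phi_t$ is an immersion at $P$ for small $t\neq0$.
This says that the ratios $\omega_v/\omega_0$, $\eta_h'/\omega_0$ and $\eta_h/\omega_0$ define a map of rank $3g-3$ at the smooth curve with coordinates $(x^0,(t,\dots,t))$.
All these forms are sections of $K+\delta_0$, so Theorem 3 follows. \qed

\section*{Appendix. Construction of the graph}

In this appendix we prove Lemma \ref{graph}.
Put $e(s)=(3s^2+s)/200$.
Let $s$ be the largest integer with $s\equiv g-1\pmod2$ and $e(s)+5s\leq g-1$.
For large $g$ we also have $g-1\leq e(s)+6s$.

Take vertices $x_1,\dots,x_s,y_1,\dots,y_s$.
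Join $x_i$ to $y_j$ independently with probability
\[
p_{ij}=\frac1{100}\left(1+\frac{i+j}{2s}\right)\in\left[\frac1{100},\frac1{50}\right].
\]
The number of edges has mean $e(s)$ and variance at most $s^2/50$.
By Chebyshev's inequality, it is within $s$ of $e(s)$ with probability at least $49/50$.
By Hoeffding's inequality, with probability tending to $1$, every degree and every number of common neighbors is within $s^{2/3}$ of its mean.
Fix a graph with all these properties.

The mean degree of $x_i$ and of $y_i$ is $(5s+1+2i)/400$.
So all degrees lie between $s/100$ and $s/50$, and each interval of bounded length contains the degrees of only $O(s^{2/3})$ vertices.
Two vertices on the same side have between $s/10^4-s^{2/3}$ and $s/2500+s^{2/3}$ common neighbors.
Hence, for large $s$, conditions (2) and (3) and the bound $d\geq48$ hold for this graph.
They continue to hold after a bounded number of edges is added or removed at each vertex.
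We make two such changes.

First we correct the parities.
There are $2s$ vertices, so the number of vertices of even degree is even.
List them in their order along a Hamiltonian path of the complete bipartite graph, and group them in consecutive pairs.
On the subpath between the members of each pair, exchange edges and non-edges.
This changes at most two edges at each vertex and fewer than $2s$ edges in all, and it makes every degree odd.
Summing the degrees on one side shows that the number $E$ of edges now satisfies $E\equiv s\equiv g-1\pmod2$.
So $g-1-E$ is even, and it lies between $2s$ and $9s$.

Next we correct the number of edges.
Write $g-1-E$ as a sum of at most $20$ even integers between $4$ and $s$.
For each summand $\ell$ in turn, add to the graph a cycle of length $\ell$ from its current bipartite complement.
Such a cycle exists because the complement has minimum degree at least $0.9s$ at every step.
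Indeed, a path with $\ell-1$ vertices can be built greedily, as it uses at most $s/2$ vertices on each side.
Its two ends lie on the same side and have at least $0.8s$ common neighbors in the complement, so one of these is unused and closes the cycle.
Adding cycles preserves the parities of the degrees, and it adds at most $40$ edges at each vertex.
The resulting graph has $g-1$ edges and satisfies (1), (2) and (3). \qed

\end{document}
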